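\documentclass[12pt,reqno]{amsart}
\usepackage{geometry,amsmath,amssymb,amsthm}
\usepackage[colorlinks,linkcolor=red,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[thm]{Example}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\cC}{{\mathcal C}}
\newcommand{\cD}{{\mathcal D}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cF}{{\mathcal F}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\id}{\mathrm{Id}}
\newcommand{\p}{\partial}
\newcommand{\bp}{\overline{\partial}}
\newcommand{\om}{\omega}
\newcommand{\sq}{\sqrt{-1}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\rk}{rk}
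\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\vol}{vol}

\title[The Hermitian-Einstein iteration on arbitrary bundles]{The Hermitian-Einstein iteration on arbitrary bundles and its optimal rate of convergence}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $E$ be an arbitrary holomorphic vector bundle over a compact Gauduchon manifold $(M,\om_g)$. We show that, whenever it is defined, the iteration
$$\Lambda_{\om_g}\left(\sq R^{h_{m+1}}\right)=(\lambda_E-\mu)h_{m+1}+\mu h_m$$
recovers the Harder--Narasimhan filtration of $E$ and its slopes. The metrics converge exactly when $E$ is polystable, and then exponentially fast. If $\om_g$ is K\"ahler, the eigenvalues of the mean curvature converge in $L^2$ at the rate $O(1/m)$ for every $E$. This rate is optimal, and it fails on a Hopf surface. The main tool is a \L ojasiewicz inequality with sharp exponent which remains valid in the presence of bubbling.
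\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper concerns the iteration
\begin{equation}\label{iteration}
\Lambda_{\om_g}\left(\sq R^{h_{m+1}}\right)=(\lambda_E-\mu)h_{m+1}+\mu h_m,\qquad \mu>0.
\end{equation}
Fan, Xiong, Yang and Yau \cite[Theorem~1.1]{FXYY} proved that it converges to a Hermitian-Einstein metric when $E$ is a stable bundle over a compact Gauduchon manifold. Cao, Sun and Zhang \cite{CSZ} proved this for K\"ahler manifolds and $\mu=\lambda_E>0$. Further background can be found in these papers and in \cite{WYY}. We remove the stability hypothesis and determine the optimal rate on K\"ahler manifolds.

Throughout, $M$ is connected of dimension $n$, $r=\rk E$, and $\|\cdot\|$ is the $L^2$ norm for $dV=\om_g^n/\int_M\om_g^n$. The stability constant of a torsion-free sheaf $\cF$ is
$$\lambda_\cF=\frac{2\pi n\int_Mc_1^{\rm BC}(\cF)\wedge\om_g^{n-1}}{\rk(\cF)\int_M\om_g^n}.$$
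Let $0=E_0\subset\dots\subset E_l=E$ be the Harder--Narasimhan filtration. Its quotients have ranks $r_a$ and stability constants $\lambda_1>\dots>\lambda_l=:\lambda_E^-$. For a Hermitian metric $h$, let $K^h$ be the endomorphism associated with $\Lambda_{\om_g}(\sq R^h)$ and let $\pi_a$ be the $h$-orthogonal projection onto $E_a$. Put
$$\Psi^h=\sum_a\lambda_a(\pi_a-\pi_{a-1}),\qquad \cE(h)=\|K^h\|_h^2,\qquad \cE_{\min}=\sum_ar_a\lambda_a^2 .$$
Along the iteration we write $\eps_m=\sup_M|K^{h_m}-\lambda_E\id|_{h_m}$.

\begin{thm}\label{thm A}
Let $E$ be a holomorphic vector bundle over a compact Gauduchon manifold $(M,\om_g)$, and let $h_0$ be any Hermitian metric on $E$. A sequence $\{h_m\}$ satisfying \eqref{iteration} exists if and only if $\mu>\lambda_E-\lambda_E^-$. It is then unique and has the following properties.
\begin{enumerate}
\item $\|K^{h_m}-\Psi^{h_m}\|_{h_m}\to0$, and
\begin{equation}\label{growth}
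\left\|\frac1m\log\left(h_0^{-1}h_m\right)+\log\left(\id+\frac{\Psi^{h_0}-\lambda_E\id}{\mu}\right)\right\|_{h_0}\longrightarrow0 .
\end{equation}
\item $\eps_m\to0$ if and only if $E$ is semistable.
\item $\{h_m\}$ converges smoothly to a Hermitian metric $h_\infty$ if and only if $E$ is polystable. In that case $h_\infty$ is Hermitian-Einstein and, for every $k$,
$$\limsup_{m\to\infty}\|h_m-h_\infty\|_{C^k}^{1/m}\leq\frac{\mu}{\mu+\nu}<1 .$$
Here $\nu$ is the minimum of $\|\bp w\|^2/\|w\|^2$ over the nonzero self-adjoint endomorphisms $w$ of $(E,h_\infty)$ orthogonal to the parallel ones.
\item If $E$ is semistable but not polystable, then $\eps_1+\dots+\eps_m\geq c\log m$ for some $c>0$. In particular, $\limsup_m m\eps_m>0$.
\end{enumerate}
\end{thm}

\noindent For semistable $E$ every $\mu>0$ is allowed. In general, \eqref{growth} recovers the Harder--Narasimhan filtration from the growth of $h_m$. Our main result is quantitative.

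\begin{thm}\label{thm B}
Let $E$ be any holomorphic vector bundle over a compact K\"ahler manifold, and let $\mu>\lambda_E-\lambda_E^-$. For every $h_0$ there is a constant $C$ such that, for all $m\geq2$,
$$\|K^{h_m}-\Psi^{h_m}\|_{h_m}^2\leq\cE(h_m)-\cE_{\min}\leq\frac{C}{m^2},$$
and the norm in \eqref{growth} is at most $Cm^{-1}\log m$. If $E$ is semistable, then moreover
$$\eps_m\leq\frac Cm,\qquad m^{-C}h_0\leq h_m\leq m^Ch_0 .$$
\end{thm}

\begin{remark}
Theorem \ref{thm B} is sharp in two respects.
\begin{enumerate}
\item By Theorem \ref{thm A}(4), the bound $O(1/m)$ cannot be improved to $o(1/m)$ for any semistable bundle that is not polystable.
\item The K\"ahler condition cannot be weakened to the Gauduchon condition. Example \ref{Hopf} is a semistable bundle over a Hopf surface for which $\eps_m$ has exact order $m^{-1/2}$. We do not determine the worst possible rate on non-K\"ahler manifolds.
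\end{enumerate}
\end{remark}

\noindent Theorem \ref{thm B} rests on the following inequality.

\begin{thm}\label{thm C}
Let $E$ be a holomorphic vector bundle over a compact K\"ahler manifold, and let $L>0$. There are a finite set $\cC\subset\R$ and a constant $C$ such that every Hermitian metric $h$ with $\sup_M|K^h|_h\leq L$ satisfies
$$\dist\left(\cE(h),\cC\right)\leq C\|DK^h\|_h^{4/3},$$
where $D$ is the Chern connection of $h$.
\end{thm}

\noindent These connections can bubble, so the inequality is not a local statement near one smooth critical point. We deduce it from the integrality of the first Chern class of approximate eigenbundles of $K^h$, after collapsing the bubbling region to real codimension four. It also applies to the Hermitian-Yang-Mills flow.

\begin{cor}\label{cor flow}
For any holomorphic vector bundle over a compact K\"ahler manifold, every solution of $h_t^{-1}\p_th_t=-2(K^{h_t}-\lambda_E\id)$ satisfies $\|K^{h_t}-\Psi^{h_t}\|_{h_t}\leq C/t$.
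\end{cor}

\begin{remark}
For the flow, convergence to the Harder--Narasimhan type, without a rate, is proved in \cite{DW,Jac,Sib} on K\"ahler manifolds and in \cite{CLZZ} on Gauduchon manifolds. As in \cite{CLZZ}, we show that the limit is independent of the initial metric and then use the approximate critical metrics of \cite{LZZ}. The latter paper also contains the analogue of \eqref{growth} for the continuity method. Unlike \cite{FXYY}, we take the Donaldson-Uhlenbeck-Yau theorem as known.
\end{remark}

\begin{remark}
Asymptotics of the flow much finer than Corollary \ref{cor flow} are known on Riemann surfaces \cite{HKKP}, and for semistable bundles whose Jordan--H\"older graded sheaf is locally free \cite{Lam}. To our knowledge, no rate was known when the graded sheaf is singular. The exponent in Theorem \ref{thm C} is that of Neeman's inequality for moment maps of torus actions \cite{Nee}. For \L ojasiewicz inequalities in Yang-Mills theory in real dimensions two and three, see \cite{Rad}.
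\end{remark}

\section{A priori estimates}

In this section and the next, $\om_g$ is Gauduchon. Thus $\Delta=\sq\Lambda_{\om_g}\p\bp$ satisfies $\int_M\Delta f\,dV=0$. We write $k=hH$, or $H=h^{-1}k$, when $k(\cdot,\cdot)=h(H\cdot,\cdot)$. If $D=\p^h+\bp$ has curvature $F$, then $K^h=\sq\Lambda_{\om_g}F$ and
\begin{equation}\label{change}
K^{hH}=K^h+\sq\Lambda_{\om_g}\bp\left(H^{-1}\p^hH\right).
\end{equation}
Endomorphisms carry the Hilbert--Schmidt norm. For this norm the ordered eigenvalues of a Hermitian matrix are $1$-Lipschitz, and $|\chi(U)-\chi(V)|\leq\sup|\chi'|\cdot|U-V|$ for Hermitian $U,V$ and smooth $\chi:\R\to\R$.

We use three known results.
\begin{enumerate}
\item[(A)] (\cite[Theorems~1.1 and 1.3]{WYY}.) If $\tau<\lambda_E^-$ and $P$ is a positive-definite Hermitian tensor, there is a unique metric $h$ with $\Lambda_{\om_g}(\sq R^h)=\tau h+P$. If $P\leq P'$, the corresponding solutions satisfy $h\leq h'$.
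\item[(B)] (\cite{LZZ}, restated in \cite[Theorem~1.3]{CLZZ}.) Given $h$, there are metrics $k_i$ with $\|K^{k_i}-\Psi^h\|_h\to0$. In particular $\cE(k_i)=\int_M\tr\left((K^{k_i})^2\right)dV\to\cE_{\min}$.
\item[(C)] (The Chern--Weil formula; see \cite{UY,Bru}.) The orthogonal projection $\pi$ onto a saturated subsheaf $\cF\subset E$ belongs to $W^{1,2}$, and
$$\int_M\tr(K^h\pi)\,dV=\rk(\cF)\lambda_\cF+\|\bp\pi\|_h^2 .$$
\end{enumerate}
Since $\Psi^h=\lambda_l\id+\sum_{a<l}(\lambda_a-\lambda_{a+1})\pi_a$, (C) gives $\int_M\tr(K^h\Psi^h)\,dV\geq\cE_{\min}=\|\Psi^h\|_h^2$. Hence
\begin{equation}\label{excess}
\|K^h-\Psi^h\|_h^2\leq\cE(h)-\cE_{\min}.
\end{equation}

Put $\tau=\lambda_E-\mu$ and assume for the rest of this section that $\tau<\lambda_E^-$. By (A), the map $h_m\mapsto h_{m+1}$ is well defined, preserves order and commutes with positive scalars. So any two iteration sequences satisfy
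\begin{equation}\label{order}
ak_0\leq h_0\leq bk_0\quad\Longrightarrow\quad ak_m\leq h_m\leq bk_m\quad\text{for all }m .
\end{equation}
For $m\geq0$ set
$$K_m=K^{h_m},\qquad Q_m=\mu^{-1}(K_m-\tau\id),\qquad\xi_m=\cE(h_m)-\cE_{\min}\geq0 .$$
For $m\geq1$, equation \eqref{iteration} says that $h_{m-1}=h_mQ_m$. Thus $Q_m$ is self-adjoint for both $h_{m-1}$ and $h_m$. The first two estimates below are essentially contained in \cite[Lemma~2.1]{FXYY} and its proof.

\begin{lemma}\label{basic}
There are constants $c,C>0$ such that, for all $m\geq1$,
\begin{gather}
C^{-1}\id\leq Q_m\leq C\id,\label{Q bound}\\
\xi_{m-1}-\xi_m\geq\|K_m-K_{m-1}\|_{h_{m-1}}^2+c\|DK_m\|_{h_m}^2,\label{dissipation}\\
\eps_{m+n+1}\leq C\|K_m-\lambda_E\id\|_{h_m}.\label{smoothing}
\end{gather}
\end{lemma}

\begin{proof}
Applying \eqref{order} with $k_m=h_{m+1}$ gives \eqref{Q bound}. Let
$$e_m=\tr\left((Q_m-\id)^2\right),\qquad \phi_m=\tr(Q_m-\id-\log Q_m).$$
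By \eqref{change}, $\mu(Q_{m-1}-Q_m)=\sq\Lambda_{\om_g}\bp(Q_m^{-1}\p^{h_m}Q_m)$. Since $\p\phi_m=\tr((Q_m-\id)Q_m^{-1}\p^{h_m}Q_m)$, the Leibniz rule yields
$$\mu\tr\left((Q_m-\id)(Q_{m-1}-Q_m)\right)=-\Delta\phi_m+|Q_m^{-1/2}\p^{h_m}Q_m|_{h_m}^2 .$$
Therefore
\begin{equation}\label{pointwise}
e_{m-1}-e_m+\frac2\mu\Delta\phi_m=|Q_{m-1}-Q_m|_{h_{m-1}}^2+\frac2\mu|Q_m^{-1/2}\p^{h_m}Q_m|_{h_m}^2 .
\end{equation}
As $\mu^2\int_Me_m\,dV=\cE(h_m)-r\lambda_E^2$, integration gives \eqref{dissipation}.

By \eqref{Q bound}, $e_m$ and $\phi_m$ are uniformly comparable for $m\geq1$. So \eqref{pointwise} implies $(c-\Delta)\phi_{m+1}\leq C\phi_m$. The maximum principle then gives $\phi_{m+n+1}\leq C(c-\Delta)^{-n-1}\phi_m$. The last operator has order $-2n-2$, so its kernel is bounded. This proves \eqref{smoothing}.
\end{proof}

\begin{prop}\label{minimizing}
The sequence $\xi_m$ decreases to zero.
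\end{prop}

\begin{proof}
Let $\{k_m\}$ be a second iteration sequence. By \eqref{order}, $b^{-1}k_m\leq h_m\leq bk_m$ with $b$ independent of $m$. Let $q_{m,i}$ be the ordered eigenvalues of $Q_m$, and let $q'_{m,i}$ be the corresponding functions for $\{k_m\}$.

Fix $N\geq1$. The metrics $h_m,\dots,h_{m+N}$ are equivalent uniformly in $m$, and $\|Q_{m+1}-Q_m\|_{h_m}\to0$ by \eqref{dissipation}. Since $h_{m+N}^{-1}h_m=Q_{m+N}\cdots Q_{m+1}$, we get
$$\|h_{m+N}^{-1}h_m-Q_m^N\|_{h_m}\to0 .$$
Both endomorphisms are $h_m$-self-adjoint, with spectra in $[C^{-N},C^N]$. Hence the logarithm of the $i$-th eigenvalue of $h_{m+N}^{-1}h_m$ is $N\log q_{m,i}+o(1)$ in $L^2$. The same holds for $\{k_m\}$. By the min-max principle, the $i$-th eigenvalues of $h_{m+N}^{-1}h_m$ and $k_{m+N}^{-1}k_m$ have ratio in $[b^{-2},b^2]$. Thus
$$\limsup_{m\to\infty}\|\log q_{m,i}-\log q'_{m,i}\|\leq\frac{2\log b}{N}.$$
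As $N$ is arbitrary, $\cE(h_m)-\cE(k_m)\to0$. By \eqref{dissipation}, $\lim_m\cE(h_m)\leq\cE(k_0)$ for every metric $k_0$. Now apply (B).
\end{proof}

\section{The proof of Theorem \ref{thm A}}

If $\tau<\lambda_E^-$, existence and uniqueness follow from (A). Conversely, if $h_1$ exists, then $K^{h_1}>\tau\id$, and (C) gives
$$r_l\tau<\int_M\tr\left(K^{h_1}(\id-\pi_{l-1})\right)dV\leq r_l\lambda_E^- .$$

\begin{proof}[Proof of (1) and (2)]
The first assertion of (1) follows from \eqref{excess} and Proposition \ref{minimizing}. If $E$ is semistable, then $\Psi^h=\lambda_E\id$, and \eqref{smoothing} gives $\eps_m\to0$. The converse follows from (C). This proves (2).

For \eqref{growth}, fix a point at which all $E_a$ are subbundles. The Hermitian metrics on the fibre form a Hadamard manifold with distance $\mathbf d(h,k)=|\log(h^{-1}k)|_h$. Put $f(s)=\mu/(s-\tau)$ and consider the geodesic ray
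$$\Gamma_t(h)=h\,f(\Psi^h)^t,\qquad t\geq0 .$$
Since $\Psi^{\Gamma_t(h)}=\Psi^h$, the maps $\Gamma_t$ form a semigroup. Since $f(\lambda_1)<\dots<f(\lambda_l)$, the squared $\Gamma_t(h)$-norm of a vector $v$ agrees, up to a factor of at most $l$, with
$$\sum_af(\lambda_a)^t\,|v\bmod E_{a-1}|_h^2,$$
where the norms are quotient norms. Hence the convex function $t\mapsto\mathbf d(\Gamma_t(h),\Gamma_t(k))$ is bounded, and so it is non-increasing. Thus $\Gamma_1$ is $1$-Lipschitz.

Now $h_{j+1}=h_jf(K_{j+1})$, and the spectra of $K_{j+1}$ and $\Psi^{h_j}$ lie in a fixed compact subset of $(\tau,\infty)$. Therefore
$$\mathbf d(h_m,\Gamma_m(h_0))\leq\sum_{j<m}\mathbf d(h_{j+1},\Gamma_1(h_j))\leq C\sum_{j<m}|K_{j+1}-\Psi^{h_j}|_{h_j}.$$
By \eqref{excess} and \eqref{dissipation}, the $j$-th summand has $L^2$ norm at most $2\sqrt{\xi_j}$. The inverse exponential map $k\mapsto\log(h_0^{-1}k)$ is $1$-Lipschitz because the curvature is non-positive. Hence
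\begin{equation}\label{growth estimate}
\left\|\log(h_0^{-1}h_m)-m\log f(\Psi^{h_0})\right\|_{h_0}\leq C\sum_{j=0}^{m-1}\sqrt{\xi_j}=o(m),
\end{equation}
which is \eqref{growth}.
\end{proof}

\begin{proof}[Proof of (3)]
A limit metric is a fixed point of \eqref{iteration}, that is, a Hermitian-Einstein metric. Such a metric exists if and only if $E$ is polystable \cite{UY,LY,LT}.

Suppose that $E$ is polystable. Comparison with a fixed point in \eqref{order} gives $C^{-1}h_0\leq h_m\leq Ch_0$. This bound and \eqref{Q bound} imply uniform $C^k$ bounds for all $k$, by the last part of the proof of \cite[Proposition~3.4]{FXYY}, which does not use stability. A subsequence therefore converges smoothly to a metric $h_\infty$, which is Hermitian-Einstein by (2). By \eqref{order}, an inequality $e^{-s}h_\infty\leq h_m\leq e^sh_\infty$ persists once it holds. So the whole sequence converges.

From now on use the metric $h_\infty$ and its Chern connection. Put $H_m=h_\infty^{-1}h_m$ and $\cL=\sq\Lambda_{\om_g}\bp\p$. By \eqref{change},
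\begin{equation}\label{near limit}
\cL H_m+\mu(H_m-H_{m-1})=\sq\Lambda_{\om_g}\left(\bp H_m\wedge H_m^{-1}\p H_m\right).
\end{equation}
Write $H_m=a_m+w_m$, with $a_m$ parallel and $w_m$ orthogonal to the parallel endomorphisms. Both are self-adjoint, $a_m\to\id$, and $w_m\to0$ uniformly. The right side of \eqref{near limit} is bounded by $C|\p w_m|^2$.

For $w$ self-adjoint and $a$ parallel, integrating $\Delta\tr(w^2)$ and $\Delta\tr(aw)$ gives
$$\int_M\tr(w\cL w)\,dV=\|\p w\|^2=\|\bp w\|^2,\qquad\int_M\tr(a\cL w)\,dV=0 .$$
Pairing \eqref{near limit} with $w_m$ and with $a_m-a_{m-1}$, we obtain
$$(1-o(1))\|\p w_m\|^2+\mu\|w_m\|^2\leq\mu\|w_m\|\|w_{m-1}\|,\qquad\|a_m-a_{m-1}\|\leq C\|\p w_m\|^2 .$$
Here $\|\p w_m\|^2\geq\nu\|w_m\|^2$, and $\nu>0$ since $2\nu$ is the first positive eigenvalue of $D^*D$. So, for large $m$,
$$\|w_m\|\leq\left(\frac{\mu}{\mu+\nu}+o(1)\right)\|w_{m-1}\|,\qquad\|a_m-a_{m-1}\|\leq C\|w_{m-1}\|^2 .$$
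This proves the asserted rate in $L^2$. Interpolation with the uniform higher-order bounds gives $\|H_m-\id\|_{C^k}\leq C_{k,\theta}\|H_m-\id\|^\theta$ for every $\theta\in(0,1)$, and (3) follows.
\end{proof}

\begin{proof}[Proof of (4)]
The indecomposable summands of $E$ are semistable with constant $\lambda_E$, and one of them, say $E'$, is not stable. Choose a saturated $\cF\subset E'$ with $0<\rk\cF<\rk E'$ and $\lambda_\cF=\lambda_E$. There is no holomorphic projection of $E$ onto $\cF$, since it would split $E'$.

The $W^{1,2}$ endomorphisms of $E$ that are almost everywhere projections onto $\cF$, not necessarily orthogonal, form a closed affine subspace. The operator $\bp:W^{1,2}\to L^2$ has closed range and finite-dimensional kernel, so the image of this subspace is closed. The image does not contain $0$. Hence the $h_m$-orthogonal projections $p_m$ onto $\cF$ satisfy $\|\bp p_m\|_{h_0}^2\geq c>0$.

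Let $\Sigma_m=\eps_1+\dots+\eps_m$. By \eqref{Q bound}, $|\log Q_j|\leq C\eps_j$, so
\begin{equation}\label{drift}
e^{-C\Sigma_m}h_0\leq h_m\leq e^{C\Sigma_m}h_0 .
\end{equation}
Together with (C), this gives
$$c\leq e^{2C\Sigma_m}\|\bp p_m\|_{h_m}^2\leq\sqrt r\,\eps_me^{2C\Sigma_m}.$$
Since $\eps_m$ is bounded, $e^{2C\Sigma_m}-e^{2C\Sigma_{m-1}}\geq c'>0$. Thus $e^{2C\Sigma_m}\geq1+c'm$, which proves (4).
\end{proof}

\section{Estimates near the bubbling region}

In this section and the next, $\om_g$ is K\"ahler, $d=2n$, and $h$ is any metric for which $K=K^h$ satisfies $|K|\leq L$. Constants depend only on $(M,\om_g)$, $E$ and $L$. For $n\geq2$, the form $\tr(F\wedge F)\wedge\om_g^{n-2}$ is a fixed positive multiple of $(|F|^2-|K|^2)\,dV$, and its integral is topological. For $n=1$, $|F|=|K|$. In either case
\begin{equation}\label{YM bound}
\|F\|\leq C .
\end{equation}

Fix a small radius $s_0\leq1$, a small constant $\epsilon_*>0$, and $p=2d$. Define the curvature scale
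$$\rho(x)=\max\left\{s\in(0,s_0]:\ s^{2-d/p}\|F\|_{L^p(B(x,s))}\leq\epsilon_*\right\}.$$
It is positive, and it is $1$-Lipschitz by inclusion of balls. Rescale $B(x,\rho(x))$ to unit size. By Uhlenbeck's theorem \cite[Theorem~1.3]{Uhl}, there is a unitary gauge on this ball in which the connection form $A$ satisfies
\begin{equation}\label{gauge}
d^*A=0,\qquad\|A\|_{C^0}+\|A\|_{W^{1,p}}\leq C .
\end{equation}
The operator $A\mapsto(d^*A,(dA)^{0,2},\Lambda dA)$ has injective symbol on skew-Hermitian $1$-forms. Its value on $A$ is bounded, since $F^{0,2}=0$ and $|K|\leq L$. Interior estimates therefore bound $A$ in $W^{1,2p}$ on the ball of half the radius. Scaling back,
\begin{equation}\label{higher}
\|F\|_{L^{2p}(B(x,\rho(x)/2))}\leq C\rho(x)^{\frac d{2p}-2}.
\end{equation}

For the rest of this section assume $n\geq2$, and put $Y(x,s)=s^{4-d}\int_{B(x,s)}|F|^2\,dV$. The next lemma and the first half of the proof of Lemma \ref{covering} are versions of the standard monotonicity and $\epsilon$-regularity arguments; compare \cite{Pri,UY}. We include proofs because only a bound on $K$ is available.

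\begin{lemma}\label{monotonicity}
For $0<s\leq t\leq s_0$ one has $Y(x,s)\leq C(Y(x,t)+t^4)$. In particular,
\begin{equation}\label{Morrey}
Y(x,s)\leq C,\qquad\int_{B(x,s)}|F|\,dV\leq Cs^{d-2}.
\end{equation}
\end{lemma}

\begin{proof}
The first assertion is trivial for $n=2$, and also when $s/t$ is bounded below. So let $n\geq3$. Choose holomorphic coordinates centred at $x$, uniformly in $x$, with $\om_g=\om_0+O(|z|)$ and $\om_0=\sq\p\bp|z|^2$. It suffices to argue with Euclidean balls $B_s$, norms and volume form $dV_0$.

Write $F=\sum F_{i\bar j}dz^i\wedge d\bar z^j$ and $K'=\sum F_{i\bar i}$, so that $|K'|\leq L+C|z||F|$. The closed form $\Theta=\tr(F\wedge F)$ satisfies
$$\Theta\wedge\om_0^{n-2}=(n-2)!\,(|F|^2-|K'|^2)\,dV_0 .$$
Let $\vartheta=\sq\p\bp\log|z|^2$. After a unitary rotation a given point is $(0,\dots,0,z^n)$, and there
\begin{align*}
\frac{\Theta\wedge\vartheta^{n-2}}{(n-2)!\,dV_0}
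&=2|z|^{4-d}\Big(\sum_{j<n}|F_{j\bar n}|^2+|F_{n\bar n}|^2-\tr(K'F_{n\bar n})\Big)\geq-\frac12|z|^{4-d}|K'|^2 .
\end{align*}
Stokes' theorem gives Lelong's identity
$$t^{4-d}\int_{B_t}\Theta\wedge\om_0^{n-2}-s^{4-d}\int_{B_s}\Theta\wedge\om_0^{n-2}=\int_{B_t\setminus B_s}\Theta\wedge\vartheta^{n-2}.$$
Consequently,
$$Y(x,s)\leq Y(x,t)+C\int_{B_t}|z|^{4-d}|K'|^2dV_0\leq Y(x,t)+Ct^4+Ct^2\sup_{s'\leq t}Y(x,s'),$$
where the last step uses a dyadic decomposition of $B_t$. The supremum is finite since $F$ is smooth, and it can be absorbed if $s_0$ is small. Taking $t=s_0$ and using \eqref{YM bound} gives \eqref{Morrey}.
\end{proof}

\begin{lemma}\label{covering}
There is $s_1\in(0,s_0/4)$ such that, for $0<t\leq s\leq s_1$, each set $\{\rho\leq t\}\cap B(x,s)$ is covered by at most $C(s/t)^{d-4}$ balls of radius $t$. Moreover, every Lipschitz function $\psi$ satisfies
\begin{equation}\label{Hardy}
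\int_M\frac{\psi^2}{\rho^2}\,dV\leq C\int_M\left(|\nabla\psi|^2+\psi^2\right)dV .
\end{equation}
\end{lemma}

\begin{proof}
Suppose that $\rho(y_0)\leq t$. If $B(y_i,\rho(y_i))$ contains a point where $\rho<\rho(y_i)/2$, call it $y_{i+1}$. Since $\min\rho>0$, this process stops at a point $y$ with
$$\dist(y,y_0)\leq2t,\qquad\rho(y)\leq t,\qquad\rho\geq\rho(y)/2\ \text{ on }B(y,\rho(y)).$$
Rescale $B(y,\rho(y))$ to unit size. On this ball $\|F\|_{L^p}=\epsilon_*$, while \eqref{higher} and a finite covering give $\|F\|_{L^{2p}}\leq C$. By H\"older's inequality, $Y(y,\rho(y))\geq c$. If $s_1$ is small, Lemma \ref{monotonicity} gives $Y(y,t)\geq c'$. Hence
$$\int_{B(y_0,3t)}|F|^2dV\geq c't^{d-4}.$$
Apply this at the points of a maximal $t$-separated subset of $\{\rho\leq t\}\cap B(x,s)$. The resulting balls lie in $B(x,4s)$ and have bounded overlap. So \eqref{Morrey} gives the covering bound.

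It follows that $\vol(\{\rho\leq t\}\cap B(x,s))\leq Ct^4s^{d-4}$. Summing over dyadic $t$ gives $\int_{B(x,s)}\rho^{-3}dV\leq Cs^{d-3}$. The Fefferman--Phong inequality \cite{Fef} states that if $1<q\leq d/2$ and $V\geq0$ satisfies $\int_{B_s}V^q\leq C_0s^{d-2q}$ on all balls of $\R^d$, then $\int V\psi^2\leq C(d,q,C_0)\int|\nabla\psi|^2$ for compactly supported $\psi$. Apply it in finitely many charts, with $V=\rho^{-2}$ and $q=3/2$. A partition of unity yields \eqref{Hardy}.
\end{proof}

The next lemma is a smooth variant of the Federer--Fleming deformation \cite{FF}.

\begin{lemma}\label{collapse}
There are constants $\delta\in(0,1)$ and $C$ with the following property. Let $X\subset\{\rho\leq\delta s_1/500\}$ be compact, and put $\Omega=\bigcup_{y\in X}B(y,100\rho(y)/\delta)$. Then there is a smooth map $\Phi:M\to M$ such that:
\begin{enumerate}
\item $|d\Phi|\leq C$, and $\Phi$ is the identity outside a compact subset of $\Omega$;
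\item near each point of $X$, the map $\Phi$ factors smoothly through an open subset of $\R^{d-4}$.
\end{enumerate}
\end{lemma}

\begin{proof}
We may assume $X\neq\emptyset$. The constant $\delta$ is fixed at the end, and no constant chosen before then depends on it. The function
$$\ell(x)=\max_{y\in X}\left(\frac{\rho(y)}{\delta}-\frac{\dist(x,y)}{100}\right)_+$$
is $\frac1{100}$-Lipschitz. It satisfies $\{\ell>0\}=\Omega$, $\ell\leq s_1/500$, and $\rho\leq\delta\ell$ on $X$.

Choose a maximal family of points $x_j\in X$ such that the balls $B(x_j,\ell_j/10)$ are disjoint, where $\ell_j=\ell(x_j)$. The family is finite, and the sets $X_j=X\cap B(x_j,\ell_j)$ cover $X$. Two intersecting balls $B(x_j,3\ell_j)$ have comparable radii. By a volume count, these balls split into $N$ classes of pairwise disjoint balls, with $N$ depending only on $M$.

We construct maps $\Phi_i=T_i\circ\Phi_{i-1}$ for $1\leq i\leq N$, starting from the identity $\Phi_0$. The map $T_i$ will be supported in the balls of class $i$ and will satisfy
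\begin{equation}\label{displacement}
\dist(T_i(x),x)\leq\frac{\ell(x)}{10N}.
\end{equation}
The Lipschitz bound on $\ell$ then gives $\dist(\Phi_i(x),x)\leq\ell(x)/5$.

Suppose that $\Phi_{i-1}$ has been constructed and is $L_{i-1}$-Lipschitz, with $L_{i-1}\geq1$. Identify a ball $B(x_j,3\ell_j)$ of class $i$ with $\{|z|<3\}\subset\R^d$ by rescaled normal coordinates. Then $\Phi_{i-1}(X_j)\subset\{|z|<3/2\}$. Since $\rho\leq2\delta\ell_j$ on $X_j$, Lemma \ref{covering} shows that, for $2\delta\leq t\leq1$, this image is covered by at most $Ct^{4-d}$ sets of diameter at most $CL_{i-1}t$.

Let $\sigma=1/(100Nd)$. Given $y\in[0,\sigma]^d$, call $z$ \emph{exceptional} if at least $d-3$ coordinates of $z-y$ are at distance at most $t$ from $\sigma\Z$. For uniformly random $y$, the probability that $\Phi_{i-1}(X_j)$ contains an exceptional point is at most
$$Ct^{4-d}\left(L_{i-1}t/\sigma\right)^{d-3}=C\left(L_{i-1}/\sigma\right)^{d-3}t .$$
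Fix $t=t_i<\sigma/4$ so that this is less than $1$. Choose $y$ so that no point of $\Phi_{i-1}(X_j)$ is exceptional.

Take a smooth staircase function $\theta:\R\to\R$ with $|\theta(s)-s|\leq\sigma$ and $|\theta'|\leq C/t_i$, locally constant on $\{\dist(s,\sigma\Z)>t_i\}$. Let it act on $\R^d$ coordinatewise. Take a fixed cutoff $0\leq\zeta\leq1$, equal to $1$ for $|z|\leq2$ and to $0$ for $|z|\geq5/2$. On our ball define
$$T_i(z)=z+\zeta(z)\left(y+\theta(z-y)-z\right).$$
Then \eqref{displacement} holds and $|dT_i|\leq C/t_i$, so we may take $L_i=CL_{i-1}/t_i$. Near each point of $\Phi_{i-1}(X_j)$, at least four components of $T_i$ are constant.

The numbers $t_1,\dots,t_N$ do not depend on $\delta$. Setting $\delta=\frac12\min_it_i$ justifies each use of Lemma \ref{covering}, and $\Phi=\Phi_N$ has the required properties.
\end{proof}

\section{The proof of Theorem \ref{thm C}}

We now allow all $n\geq1$. For $n=1$ the function $\rho$ has a uniform positive lower bound, so \eqref{Hardy} still holds. Let $\kappa_1\geq\dots\geq\kappa_r$ be the eigenvalues of $K$, and set
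$$a_i=\int_M\kappa_i\,dV,\qquad A_k=a_1+\dots+a_k,\qquad\gamma_k=a_k-a_{k+1}.$$
Since $|\nabla\kappa_i|\leq|DK|$, the Poincar\'e inequality gives
\begin{equation}\label{Poincare}
\|\kappa_i-a_i\|\leq C\|DK\| .
\end{equation}

\begin{prop}\label{quantization}
There is a finite set $\cD\subset\R$, independent of $h$, such that whenever $\gamma_k>0$,
$$\dist(A_k,\cD)\leq C\gamma_k^{-2}\|DK\|^2 .$$
\end{prop}

\begin{proof}
Put $\eta=\gamma_k^{-2}\|DK\|^2$. Since $A_k$ is bounded, we may put $0$ in $\cD$ and assume that $\eta$ is smaller than a fixed constant.

\emph{Step 1: an approximate eigenbundle.} Choose a smooth $\chi:\R\to[0,1]$ with $|\chi'|\leq C/\gamma_k$, equal to $0$ below $a_{k+1}+\gamma_k/3$ and to $1$ above $a_k-\gamma_k/3$. Then $u=\chi(K)$ satisfies $\|Du\|^2\leq C\eta$. On the set
$$G=\left\{|\kappa_k-a_k|\leq\gamma_k/3,\ |\kappa_{k+1}-a_{k+1}|\leq\gamma_k/3\right\},$$
$u$ is the spectral projection of $K$ for its $k$ largest eigenvalues. By \eqref{Poincare}, $\vol(M\setminus G)\leq C\eta$.

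We smooth $u$ at the scale $\rho$. Choose a smooth function $W$ with $\rho^{-2}\leq W\leq2\rho^{-2}$. Let $v$ minimize $\int_M(|Dv|^2+W|v-u|^2)\,dV$ among self-adjoint endomorphisms. Comparison with $u$ gives
\begin{equation}\label{v energy}
\|Dv\|^2+\|v-u\|^2\leq C\eta .
\end{equation}
The minimizer is smooth and solves $D^*Dv=W(u-v)$. The maximum principle gives $|v|\leq\sup|u|\leq\sqrt r$. On $B(x,\rho(x)/2)$, after rescaling by $\rho(x)^{-1}$, the right side of the equation is bounded. The interior $W^{2,p}$ estimate in the gauge \eqref{gauge} therefore yields
\begin{equation}\label{v gradient}
|Dv|\leq C/\rho .
\end{equation}

Let $\psi$ be the pointwise distance from $v$ to the set of orthogonal projections of rank $k$. Parallel transport preserves this set, so $|\nabla\psi|\leq|Dv|$. Also $\psi$ is bounded, and $\psi\leq|v-u|$ on $G$. Hence $\|\psi\|^2\leq C\eta$, and \eqref{Hardy} gives
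\begin{equation}\label{psi}
\int_M\psi^2\rho^{-2}\,dV\leq C\eta .
\end{equation}
The compact set $X=\{\psi\geq1/4\}$ has volume at most $C\eta$.

Fix a smooth $\chi_1:\R\to[0,1]$, equal to $0$ below $1/4$ and to $1$ above $3/4$, and put $P=\chi_1(v)$. Then $\|DP\|^2\leq C\eta$, and $P$ is an orthogonal projection of rank $k$ on $M\setminus X$. On $G\setminus X$ both $P$ and $u$ are projections. Their difference $U=P-u$ therefore satisfies
$$uUu=-uU^2u,\qquad(\id-u)U(\id-u)=(\id-u)U^2(\id-u).$$
On this set $K$ commutes with $u$ and $U=\chi_1(v)-\chi_1(u)$, so $|\tr(KU)|\leq C|U|^2\leq C|v-u|^2$. The complement of $G\setminus X$ has volume at most $C\eta$. By \eqref{v energy},
\begin{equation}\label{degree approx}
\left|A_k-\int_M\tr(KP)\,dV\right|\leq C\eta .
\end{equation}

\emph{Step 2: collapsing $X$.} By \eqref{v gradient}, $\psi\geq1/8$ on $B(y,c\rho(y))$ for each $y\in X$. Hence
\begin{equation}\label{cost}
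\int_{B(y,\rho(y))}\psi^2\rho^{-2}\,dV\geq c\rho(y)^{d-2},\qquad y\in X .
\end{equation}
If $n=1$ and $\eta$ is small, \eqref{psi} and \eqref{cost} force $X=\emptyset$. We then take $\Omega=\emptyset$ and let $\Phi$ be the identity.

If $n\geq2$ and $\eta$ is small, they show that $\rho\leq\delta s_1/500$ on $X$. Let $\Omega$ and $\Phi$ be given by Lemma \ref{collapse}. By Vitali's lemma there are disjoint balls $B(y_i,100\rho(y_i)/\delta)$, with $y_i\in X$, whose fivefold enlargements cover $\Omega$. From \eqref{Morrey}, \eqref{cost} and \eqref{psi} we get
\begin{equation}\label{Omega}
\int_\Omega|F|\,dV\leq C\sum_i\rho(y_i)^{d-2}\leq C\eta .
\end{equation}

\emph{Step 3: integrality.} Consider the smooth real $2$-form
$$\beta=\frac{\sq}{2\pi}\tr\left(PF+P\,DP\wedge DP\right)$$
on $M$. By \eqref{YM bound}, $\|\beta\|_{L^1}\leq C$. On $M\setminus X$ it is the first Chern form of the subbundle $\operatorname{Im}P$. For a closed $(d-2)$-form $\alpha$ define
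$$J(\alpha)=\int_M\beta\wedge\Phi^*\alpha .$$
We have $d\beta=0$ outside $X$, while $\Phi^*$ annihilates all $(d-3)$-forms near $X$. By Stokes' theorem, $J(\alpha)$ depends only on the cohomology class of $\alpha$.

We claim that $J$ takes integer values on integral classes. The compact set $\Phi(X)$ lies in finitely many smooth images of open subsets of $\R^{d-4}$. By transversality, every class in $H_2(M,\Z)$ is represented by a cycle in $M'=M\setminus\Phi(X)$. By Poincar\'e duality, an integral class of degree $d-2$ on $M$ thus has a representative $\alpha$ which is compactly supported in $M'$ and integral in $H_c^{d-2}(M')$. The map $\Phi:\Phi^{-1}(M')\to M'$ is proper, so $\Phi^*\alpha$ is integral in $H_c^{d-2}(\Phi^{-1}(M'))$. Since $\Phi^{-1}(M')$ misses $X$, the form $\beta$ represents an integral class there. This proves the claim.

Fix closed forms $\alpha_1,\dots,\alpha_s$ whose classes are integral and form a basis of $H^{d-2}(M,\R)$. The integers $J(\alpha_i)$ are bounded independently of $h$, because $|d\Phi|\leq C$. Hence $J(\om_g^{n-1})$ lies in a fixed finite set. Finally, $\Phi^*\om_g^{n-1}-\om_g^{n-1}$ is bounded and supported in $\Omega$, so
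$$\left|\frac{2\pi n\,J(\om_g^{n-1})}{\int_M\om_g^n}-\int_M\tr(KP)\,dV\right|\leq C\|DP\|^2+C\int_\Omega|F|\,dV\leq C\eta$$
by \eqref{Omega}. Together with \eqref{degree approx}, this proves the proposition.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm C}]
Put $t=\|DK\|^{2/3}$. Since $\cE(h)\leq L^2$, we may put $0$ in $\cC$ and assume $t\leq1$. Call an index $k\in\{1,\dots,r-1\}$ a \emph{break} if $\gamma_k>t$. The breaks divide $\{1,\dots,r\}$ into consecutive blocks.

Let $b\in\R^r$ be the vector which is constant on each block and whose partial sums $B_k=b_1+\dots+b_k$ are prescribed as follows: $B_r=A_r=r\lambda_E$, and at each break $B_k$ is a point of $\cD$ nearest to $A_k$. Only finitely many vectors $b$ arise in this way. Put the numbers $|b|^2$ in $\cC$.

At a break, Proposition \ref{quantization} gives
\begin{equation}\label{break}
|A_k-B_k|\leq Ct^3\gamma_k^{-2}\leq Ct .
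\end{equation}
On each block the entries of $a=(a_1,\dots,a_r)$ vary by at most $rt$. Hence $|a-b|\leq Ct$. Summation by parts gives
$$|a|^2-|b|^2=2\sum_{k=1}^{r-1}\gamma_k(A_k-B_k)-|a-b|^2 .$$
Each term of the sum is $O(t^2)$. At a break this follows from \eqref{break} and $\gamma_k>t$. Elsewhere it follows from $\gamma_k\leq t$ and $|a-b|\leq Ct$. By \eqref{Poincare}, $\cE(h)=|a|^2+O(t^3)$. Therefore $\left|\cE(h)-|b|^2\right|\leq Ct^2=C\|DK\|^{4/3}$.
\end{proof}

\section{The proof of Theorem \ref{thm B}}

\begin{proof}[Proof of Theorem \ref{thm B}]
By \eqref{Q bound}, Theorem \ref{thm C} applies to all $h_m$ with one value of $L$. By Proposition \ref{minimizing} and \eqref{dissipation}, $\cE(h_m)\to\cE_{\min}$ and $\|DK_m\|\to0$. So $\cE_{\min}\in\cC$, and for large $m$ it is the point of $\cC$ nearest to $\cE(h_m)$. Thus $\xi_m\leq C\|DK_m\|^{4/3}$, and \eqref{dissipation} gives
$$\xi_m+c\,\xi_m^{3/2}\leq\xi_{m-1}$$
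for all $m$ larger than some $m_0\geq1$.

Let $z_m=C_1/m^2$, with $C_1$ so large that $\xi_{m_0}\leq z_{m_0}$ and $c\sqrt{C_1}\geq16$. Then $z_{m-1}-z_m\leq16C_1m^{-3}\leq cz_m^{3/2}$ for $m\geq2$. Since $x\mapsto x+cx^{3/2}$ is increasing, induction gives $\xi_m\leq C_1/m^2$ for $m\geq m_0$.

The assertions for general $E$ now follow from \eqref{excess} and \eqref{growth estimate}. If $E$ is semistable, \eqref{smoothing} gives $\eps_m\leq C/m$. The bounds on $h_m$ then follow from \eqref{drift}, which holds for every iteration sequence.
\end{proof}

The same argument with an exponent larger than $4/3$ would give $\eps_m=o(1/m)$ for semistable $E$. By Theorem \ref{thm A}(4), the exponent in Theorem \ref{thm C} is therefore optimal.

\begin{proof}[Proof of Corollary \ref{cor flow}]
Along the flow, $\sup_M|K^{h_t}|$ is non-increasing, and $\xi(t)=\cE(h_t)-\cE_{\min}$ satisfies $\xi'=-2\|DK^{h_t}\|^2$ and $\xi(t)\to0$; see \cite[Section~2.2 and Theorem~1.4]{CLZZ}. As above, $\cE_{\min}\in\cC$ and $\xi'\leq-c\,\xi^{3/2}$ for large $t$. Hence $\xi(t)\leq C/t^2$, and \eqref{excess} applies.
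\end{proof}

\begin{example}\label{Hopf}
Let $M=(\C^2\setminus\{0\})/(z\sim2z)$, with the Gauduchon metric $\om_g=|z|^{-2}\sq\sum dz^i\wedge d\bar z^i$. For $t=\log|z|^2$, the forms $\p t$ and $\bp t$ descend to $M$, and
$$\sq\Lambda_{\om_g}\p\bp t=\sq\Lambda_{\om_g}(\p t\wedge\bp t)=1 .$$
Let $E=M\times\C^2$ with holomorphic structure $\bp+N\bp t$, where $Ne_1=0$ and $Ne_2=e_1$. It is an extension of $\mathcal O_M$ by $\mathcal O_M$, so it is semistable with $\lambda_E=0$.

Take any $\mu>0$ and any constant metric $h_0$. The group $\R_{>0}\times U(2)$ acts transitively on $M$ and preserves all the data. By uniqueness, every $h_m$ is constant.

A constant metric $h$ has Chern connection $d+N\bp t-N^*\p t$. Put $y=|N|_h^2=h(e_1,e_1)^2/\det h$. In the unitary frame obtained from $(e_1,e_2)$ by the Gram--Schmidt process,
$$K^h=N+N^*+[N,N^*]=\begin{pmatrix}y&\sqrt y\\ \sqrt y&-y\end{pmatrix}.$$
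The equation $h_{m-1}=h_m(\id+\mu^{-1}K_m)$ gives
$$y_{m-1}=\frac{y_m(\mu+y_m)^2}{\mu^2-y_m-y_m^2},\qquad\text{that is,}\qquad\frac1{y_m}-\frac1{y_{m-1}}=\frac{2\mu+1+2y_m}{(\mu+y_m)^2}.$$
So $y_m$ decreases to $0$ and $my_m\to\mu^2/(2\mu+1)$. Since $\eps_m^2=\|K_m\|^2=2y_m+2y_m^2$,
$$\lim_{m\to\infty}m\,\eps_m^2=\frac{2\mu^2}{2\mu+1}.$$
Thus Theorem \ref{thm B}, and with it Theorem \ref{thm C}, fails on this Gauduchon surface.
\end{example}

\end{document}
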